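# The price of anarchy in fluid queueing networks: a sharp bound for the concert game, and no bound with travel times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Honnappa and Jain proved that the concert queueing game on parallel queues has price of anarchy at most 2. We determine the exact worst case over all acyclic networks and all opening times. It is $1+\sqrt{1+\beta/(\alpha+\beta)}$, where $\alpha$ and $\beta$ are the unit costs of waiting and of lateness. If moving between queues takes time, no constant bound exists. This follows from our second theorem: the makespan price of anarchy of Nash flows over time, conjectured to be $e/(e-1)$, is unbounded.

## 1. Model and results

### The model

A *network* is a finite acyclic digraph with source $s$ and sink $t$, in which every node is reachable from $s$. Each arc $e$ is a FIFO fluid queue with capacity $\mu_e\in(0,\infty)$ and opening time $T_e\ge0$, followed by a travel time $\tau_e\ge0$.

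Each user in a population of mass $M$ chooses an arrival time $\sigma\in\mathbb R$ and an $s$–$t$ path $P$. A *profile* is a family $(\nu_P)$ of atomless measures on $\mathbb R$, with bounded support and total mass $M$. Let $A_e(\theta)$ be the mass that has joined $e$ by time $\theta$. A user who joins $e$ at time $\theta$ reaches its head at time

$$E_e(\theta)=\tau_e+\sup_{r\le\theta}\Big\{\max(r,T_e)+\frac{A_e(\theta)-A_e(r)}{\mu_e}\Big\}.\tag{1}$$

This defines the dynamics in topological order. We use the standard properties of a fluid queue:

- $E_e$ is continuous and nondecreasing.
- The service rate is zero before $T_e$ and never exceeds $\mu_e$.
- Throughout $(\max(\theta,T_e),\,E_e(\theta)-\tau_e)$, the queue serves at rate $\mu_e$, and it serves users who joined before $\theta$.

Let $\theta_P(\sigma)$ be the departure time of a user who chooses $(\sigma,P)$. Let $\ell_v(\sigma)$ be the earliest time at which a user arriving at $\sigma$ could reach $v$. Both functions are continuous and nondecreasing. The cost of $(\sigma,P)$ is

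$$c(\sigma,P)=\alpha(\theta_P(\sigma)-\sigma)+\beta\,\theta_P(\sigma),\qquad \alpha,\beta>0 .$$

A profile is an *equilibrium with cost $C$* if $c\ge C$ everywhere and $c=C$ for almost every user. Let OPT be the infimum of the total cost over all profiles. The *price of anarchy* is the supremum of $CM/\mathrm{OPT}$ over equilibria.

### Previous results

For one queue the price of anarchy is 2 (Jain, Juneja and Shimkin [2]). For parallel queues with arbitrary opening times and no travel times, Honnappa and Jain [1] found the equilibrium and proved the bound 2. Their journal version also treats tandem, trellis and feedforward networks by reduction to parallel ones; see the survey [3, §5.2]. Later work solves particular small networks [4, 5]. I know of no earlier sharp bound for arbitrary topology and opening times.

Networks with travel times have mostly been studied through *Nash flows over time* (Koch and Skutella [6]). Here all $T_e=0$, users arrive at a fixed rate $u$ during $[0,M/u]$, and almost every user takes a quickest path. The *makespan price of anarchy* is the time of the last departure, divided by the least time in which mass $M$ can be delivered with inflow rate at most $u$.

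Its worst case is at least $e/(e-1)$, and this value has been conjectured to be exact (see [8]). The matching upper bound is known if one may reduce capacities [7] or reduce the inflow rate [8]. It is also known for certain series-parallel networks [8, 9]. Whether the ratio is bounded at all is posed as open in [11]. A paper of November 2026 [10] reports that a monotonicity conjecture implying the bound has been refuted, and that bounds are known only in the special cases above. I know that refutation only through [10].

### New results

Put

$$q=\frac{\beta}{\alpha+\beta},\qquad\gamma=1-q,\qquad\rho=\sqrt{1+q}.$$

**Theorem 1.** Every network has an equilibrium. If all travel times are zero, every equilibrium satisfies

$$CM\le(1+\rho)\,\mathrm{OPT}.$$

The constant is sharp for every $\alpha,\beta>0$: for any smaller constant, there is a network with zero travel times in which every equilibrium violates the inequality.

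So the bound 2 fails in general networks for all cost parameters, and the best uniform bound is $1+\sqrt2$. Proposition 7 shows that the explicit equilibrium and the bound 2 of [1] do extend to every topology when only the entry queues open late.

**Theorem 2.** For every integer $K\ge4$ there is a network with $2^{2^{O(K)}}$ arcs, together with a finite inflow rate and a mass, whose makespan price of anarchy exceeds $K/208$.

**Corollary 3.** With travel times, the price of anarchy of the concert game is unbounded over networks and cost parameters, even if all queues open at time 0.

## 2. Existence and no overtaking

**Lemma 4.** Every network has an equilibrium.

*Proof.* We truncate densities and take a fixed point, as is customary in dynamic traffic assignment [14].

By (1), there is a constant $C_0$ such that $c(\sigma,P)\le C_0$ for all profiles, all paths and all $\sigma\in[0,1]$. Also $c(\sigma,P)\ge\min(\alpha,\beta)|\sigma|$. Fix $L>1+C_0/\min(\alpha,\beta)$ and $B>\max(M,\max_e\mu_e)$. Let $H$ be the set of profiles with densities $0\le h_P\le B$ supported on $[-L,L]$. It is convex, and it is compact and metrizable in the weak topology of $L^2$.

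Suppose $h^k\to h$ weakly. We claim that $E_e^k\to E_e$ uniformly for every $e$. Assume this for the arcs preceding $e$. Then the distributions of joining times at $e$ converge weakly. Their limit is atomless, so $A_e^k\to A_e$ uniformly, and (1) gives the claim for $e$.

Hence the cost functions $c_{h^k}$ converge uniformly on $[-L,L]$. The correspondence

$$h\mapsto\operatorname*{argmin}_{h'\in H}\sum_P\int c_h(\sigma,P)\,h'_P(\sigma)\,d\sigma$$

therefore has a closed graph and nonempty convex values. By the Kakutani–Fan–Glicksberg theorem it has a fixed point $h$.

There is then a threshold $C$ such that $h_P=B$ a.e. on $\{c<C\}$ and $h_P=0$ a.e. on $\{c>C\}$, within $[-L,L]$. Since $B>M$, we have $C\le C_0$. So $c>C$ whenever $|\sigma|\ge L$.

Suppose $c(\sigma_1,P)<C$. Let $\sigma_0$ be the last earlier time with $c(\sigma_0,P)=C$. Mass $B(\sigma_1-\sigma_0)$ takes $P$ between these times. The capacity of the last arc of $P$ forces $\theta_P(\sigma_1)-\theta_P(\sigma_0)\ge\sigma_1-\sigma_0$. This gives $c(\sigma_1,P)>C$, a contradiction. ∎

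**Lemma 5.** In equilibrium, almost every user $(\sigma,P)$ reaches each node $v$ of $P$ at time $\ell_v(\sigma)$.

*Proof.* Almost every user has cost $C$ and satisfies $\nu_P((\sigma-h,\sigma))>0$ for all $h>0$. Since capacities are finite, the second property gives $\theta_P(\sigma-h)<\theta_P(\sigma)$.

Suppose such a user could reach $v$ strictly earlier. By continuity, for small $h$ it could reach $v$ no later than the user $(\sigma-h,P)$ does. Following $P$ from there, it would leave by $\theta_P(\sigma-h)$ and pay less than $C$. ∎

From now on we discard the exceptional null set of users.

## 3. The upper bound in Theorem 1

In Sections 3 and 4 all travel times are zero. Let $g(\theta)$ be the maximum static $s$–$t$ flow through the arcs open at time $\theta$. It is a nondecreasing step function.

Fix an equilibrium and put $\theta^*=C/\beta$. Every user leaves by time $\theta^*$. Its arrival time $\sigma$ and departure time $\theta$ satisfy

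$$\theta-\gamma\sigma=q\theta^*.\tag{2}$$

The next lemma extends to opening times a cut argument of the kind used in [6].

**Lemma 6.** At almost every time $\theta\in(0,\theta^*)$, the departure rate is at least $g(\theta)$. In particular, $\int_0^{\theta^*}g\le M$.

*Proof.* Take $\theta<\theta^*$ that is not an opening time and has $g(\theta)>0$.

If $\sigma$ is very negative, nobody reaches any node $v$ before $\ell_v(\sigma)$. Then $E_e(\ell_v(\sigma))=\max(\ell_v(\sigma),T_e)$ for each arc $e=vw$, so $\ell_t(\sigma)\le\theta$. On the other hand $\ell_t(\theta)>\theta$, because $\beta\theta<C$. So we can choose $\sigma<\theta$ with $\ell_t(\sigma)=\theta$.

The set $S=\{v:\ell_v(\sigma)<\theta\}$ contains $s$ but not $t$. The arcs that leave $S$ and are open at time $\theta$ have total capacity at least $g(\theta)$. Each such arc $e=vw$ has $E_e(\ell_v(\sigma))\ge\ell_w(\sigma)\ge\theta$.

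Take $h>0$ so small that $\theta-h>\max(\ell_v(\sigma),T_e)$ for all these arcs. During $(\theta-h,\theta)$, each of them serves mass $\mu_eh$ of users who joined it before $\ell_v(\sigma)$. No user is counted twice, since it would have to join the second arc after time $\theta-h$.

These users arrived at $s$ before $\sigma$, so they leave by $\ell_t(\sigma)=\theta$. Thus mass at least $g(\theta)h$ leaves during $(\theta-h,\theta]$. The cumulative departure function is Lipschitz, and the lemma follows. ∎

We now bound the total cost $J$ of an arbitrary profile. The argument uses a cost threshold, in the spirit of the cost horizon of [15].

For $0\le r\le\xi$, the users with $\sigma^+\ge r$ and $\theta\le\xi$ have mass at most $(\xi-r)g(\xi)$. Indeed, each is served during $[r,\xi]$ by an arc of a fixed minimum cut of the network open at time $\xi$.

Put $b=\theta^*/\rho$. For each $\xi\in[0,b]$, apply this bound with $r=(\xi-qb)^+/\gamma$. A user is counted exactly when $\theta\le\xi\le qb+\gamma\sigma^+$. Since $\sigma^+\le\theta$, this interval lies in $[0,b]$ whenever it is nonempty. Its length is at least $qb-(\theta-\gamma\sigma)$, and $\theta-\gamma\sigma$ is the user's cost divided by $\alpha+\beta$. Integrating over $\xi$ gives

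$$qbM-\frac{J}{\alpha+\beta}\le\int_0^b w(\xi)g(\xi)\,d\xi,\qquad w(\xi)=\min\Big(\xi,\frac{q(b-\xi)}{\gamma}\Big).\tag{3}$$

Set $w=0$ beyond $b$, and put $a=(\rho-1)b$. We claim that

$$\int_x^{\theta^*}w\le a(\theta^*-x)\qquad(0\le x\le\theta^*).\tag{4}$$

For $x\le qb$, the left side is $(qb^2-x^2)/2$, and the right side exceeds it by $(x-a)^2/2$. On $[qb,\theta^*]$, the left side is convex and (4) holds at both endpoints. This proves (4).

On $[0,\theta^*]$, the function $g$ is a nonnegative combination of indicators of intervals $[x,\theta^*]$. So (4) and Lemma 6 give $\int wg\le a\int_0^{\theta^*}g\le aM$. By (3),

$$\frac{J}{\alpha+\beta}\ge(qb-a)M=(\rho-1)\theta^*M .$$

Finally, $CM/(\alpha+\beta)=q\theta^*M=(\rho^2-1)\theta^*M$. Hence $CM\le(1+\rho)J$. ∎

**Proposition 7.** Suppose $T_e=0$ for every arc that does not leave $s$. Then $\theta^*$ is determined by $\int_0^{\theta^*}g=M$. Every equilibrium has total arrival density $\gamma\,g(\gamma\sigma+q\theta^*)$ for $\sigma\le\theta^*$. The price of anarchy is

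$$M\theta^*\Big/\int_0^{\theta^*}\theta g(\theta)\,d\theta\ \le\ 2 .$$

*Proof.* When only the capacities of source arcs increase, minimum cuts can be chosen with increasing source sides [16]. Call these $S_\xi$, for $\xi\ge0$.

In any profile, consider a user's first service that takes it, at some time $\xi$, to a node outside $S_\xi$. Because the sets increase, the tail of that arc lies in $S_\xi$. Hence at most $\int_0^\theta g$ users leave by time $\theta$.

With Lemma 6, this shows that the equilibrium departure rate equals $g$ on $(0,\theta^*)$. Equation (2) then gives the arrival density.

The same departure bound gives $\mathrm{OPT}\ge\beta\int_0^{\theta^*}\theta g(\theta)\,d\theta$. Equality is attained by sending a maximum flow at each instant, with no waiting. The integral is at least $M\theta^*/2$ because $g$ is nondecreasing. ∎

## 4. Sharpness in Theorem 1

A planner can push users through bottlenecks before a later queue opens. We build a grid in which a small first wave of selfish users destroys this opportunity.

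Let $N\ge2$, $L=N^2$, $m=L/(\rho-1)$ and $M=Nm$. Take nodes $v_{j,k}$ in rows $0\le j\le N$ and columns $0\le k\le L$. Identify all nodes with $j=0$ or $k=0$ with $s$, and let $t=v_{N,L}$. For $j,k\ge1$ there are:

- a horizontal arc $v_{j,k-1}\to v_{j,k}$ of capacity 1, opening at time 0;
- a vertical arc $v_{j-1,k}\to v_{j,k}$ of capacity $N^2LM$, opening at time $k$, unless $(j,k)=(1,L)$.

Once a column is open, its vertical arcs delay a user by at most $\zeta=1/(NL)$ in total.

**The planner.** Send users along each row at rate 1 during $[0,m]$, and then along the last column. Each has $\theta\le\max(\sigma,L)+\zeta$. Therefore

$$\frac{\mathrm{OPT}}{\alpha+\beta}\le N\Big(\frac{L^2+qm^2}{2}+\zeta m\Big)=M\big(\rho(\rho-1)m+\zeta\big).\tag{5}$$

**The first wave.** Fix any equilibrium. By (2), users leave in their order of arrival. The $N$ horizontal arcs into column $L$ form a cut, so $\theta^*\ge m>L$.

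Before time $L$, only one arc into $t$ is open. By Lemma 6 the departure rate is exactly 1 on $(0,L)$. Call the users who leave in this interval the *first wave*, and index them by their departure time $x$. They arrive before time 0, by (2) and $L<qm$.

By Lemma 5, a first-wave user who visits $v_{j,k}$, with $1\le k<L$, does so by time $k+\zeta$, since it could have used column $k$. Call a first-wave user *irregular* if some horizontal arc delivers it to a node $v_{j,k}$ at time $k$ or later, and *regular* otherwise. The irregular users have mass at most $NL\zeta=1$.

For any user, let $k_j$ be the last column it visits in row $j$, and let $h_j$ be the time it reaches $v_{j,k_j}$. Put $k_j=h_j=0$ if it skips the row. Call the user *early in row $j$* if $h_j<k_j$. Put $z_j=\min(h_j,k_j)$.

Before time $k$, the node $v_{j,k}$ is fed only horizontally, at rate at most 1. So a user who is at $v_{j,k}$ before time $k$ meets no queue in the rest of row $j$. This has three consequences.

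**(a)** *Among users early in row $j$, the times $h_j$ have density at most 1.* Such a user entered the row at a column at most $h_j$. It therefore left the horizontal arc into column $\lfloor h_j\rfloor+1$ exactly at time $h_j$.

**(b)** *If a user is early in row $j$ with $h_j=\theta$, then every user who arrived before it has $z_j\le\theta$.* The early user could reach every $v_{j,k}$ with $k>\theta$ by time $\theta$. So could any user who arrived before it. Now apply Lemma 5.

**(c)** *Regular users have $h_{j+1}\le k_j+1$ for $1\le j<N$.* Such a user reaches $v_{j+1,k_j}$ by time $k_j+\zeta$. If it continues horizontally, it reaches the next node before time $k_j+1$ and waits no more in that row.

**Claim.** A regular user with index $x$ has $z_j\ge x-2(N-j)$ for all $1\le j\le N$.

*Proof.* We have $z_N=x$. Assume the claim for row $j+1$, and put $\kappa=2(N-j)$. By (c), a regular user with index $y$ who is not early in row $j$ has

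$$z_j=k_j\ge h_{j+1}-1\ge y-\kappa+1 .$$

Now let a regular user $x$ be early in row $j$, with $h_j=\theta$. Let $y_0$ be the supremum of the indices below $x$ of regular users who are not early in row $j$. Put $y_0=0$ if there are none.

By (b), $\theta\ge y_0-\kappa+1$. Also by (b), all regular users with index in $(y_0,x)$ are early with $h_j\in[y_0-\kappa+1,\theta]$. Their mass is at least $x-y_0-1$. By (a),

$$x-y_0-1\le\theta-y_0+\kappa-1,$$

so $\theta\ge x-\kappa$. ∎

Some regular user has index at least $L-2$, and hence $z_j\ge L-2N$ in every row. By (b), no user outside the first wave enters column $L$ before time $L-2N$. Thus $M-L\le N(\theta^*-L+2N)$, which gives $\theta^*\ge\rho m-3N$. With (5),

$$\frac{CM}{\mathrm{OPT}}\ge\frac{(\rho^2-1)(\rho m-3N)}{\rho(\rho-1)m+\zeta}\longrightarrow1+\rho\qquad(N\to\infty).$$

This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

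The auxiliary notation of Sections 3 and 4 is no longer in force.

The idea is as follows. A short burst of users, sent through queues of capacities $\frac12,\frac14,\dots,2^{-n}$, blocks about $n$ short routes at once. But it emerges stretched in time by a factor $2^n$. We compress it again by passing it through queues of doubling capacities that already hold backlogs. We call these queues *batteries*. Creating the backlogs one at a time would cost as much mass as was gained. Instead, each stream of users charges $K$ batteries in series, and this factor $K$ becomes the price of anarchy.

### 5.1 Certificates for Nash flows

We describe a flow by node labels, as in [6]. For now, allow arbitrary real travel times, called *lags*. Also allow arcs of infinite capacity, called *wide* arcs.

Users are indexed by $x\in[0,X]$. Let $f(x)$ be a static $s$–$t$ flow of constant value $\Phi$, not constrained by the capacities, with each $f_e$ a step function. Let the *labels* $L_v(x)$ be continuous, nondecreasing and piecewise linear, with $L_s(x)=\eta x$ for some $\eta>0$ and with $L_t(0)=0$. For $e=vw$ put

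$$Y_e(x)=\tau_e+\max_{0\le\xi\le x}\Big\{L_v(\xi)+\frac1{\mu_e}\int_\xi^xf_e\Big\}.\tag{6}$$

**Lemma 8.** Suppose that for every arc $e=vw$,

$$L_w\le Y_e,\quad\text{with equality wherever } f_e>0.\tag{7}$$

Replace each lag by $\tau_e+L_v(0)-L_w(0)$, and give the wide arcs sufficiently large finite capacities. Then travel times are nonnegative and the lengths of $s$–$t$ paths are unchanged. Moreover, there is a Nash flow over time with inflow rate $\Phi/\eta$ and mass $\Phi X$ in which users with index $x$ leave at time $L_t(x)$.

*Proof.* Nonnegativity is (7) at $x=0$. The changes telescope to zero along an $s$–$t$ path. Subtracting $L_v(0)$ from each label preserves (7) with the new lags, so assume all labels start at 0.

Wherever flow passes through $v$, the slope of $L_v$ is at least some positive constant. To see this, trace the flow back along wide arcs until reaching either $s$ or an arc of finite capacity, where $Y_e'\ge f_e/\mu_e$. So large finite capacities on the wide arcs leave (6) unchanged.

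Release the users with index $x$ at time $\eta x$ along a path decomposition of $f(x)$. We show in topological order that they pass each node $v$ of their path at time $L_v(x)$. If this holds at $v$, then for $e=vw$ we have $A_e(L_v(x))=\int_0^xf_e$. So (1) gives $E_e(L_v(x))=Y_e(x)$, and the equality in (7) continues the induction.

The inequality in (7) and the monotonicity of $E_e$ show that no route reaches $t$ before $L_t(x)$. ∎

We use three immediate consequences of (6).

- **(P1)** The slope of $Y_e$ lies between $f_e/\mu_e$ and $\max(f_e/\mu_e,L_v')$.
- **(P2)** If $f_e/\mu_e\le L_v'$ on $[0,x]$, then $Y_e=L_v+\tau_e$ there.
- **(P3)** Let $e$ have lag 0 and no flow before $x_0$. Define its *lead* at $x\ge x_0$ as $L_v(x_0)+\mu_e^{-1}\int_{x_0}^xf_e-L_v(x)$. If the lead is never negative, then $Y_e'=f_e/\mu_e$ from $x_0$ on. We then say that $e$ is *busy from $x_0$*.

### 5.2 The core network

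We take $X=2$ and refer to $x$ as time. Set

$$\varepsilon=\frac1K,\quad \Lambda=1+4\varepsilon,\quad W=\frac{\varepsilon^2}{10},\quad D=2^{-K-4}W,$$

$$B=\frac{5^K}{D},\quad n=3KB,\quad N=n+K,\quad \delta=2^{-n}D .$$

The number $\eta>0$ is chosen last, sufficiently small. The notation $o(1)$ refers to $\eta\to0$ with everything else fixed. The sink has label $L_t(x)=\Lambda x$. Lags are zero unless stated otherwise.

**Clocks.** There are two nodes $y,z$ and four arcs:

| arc | $s\to y$ | $y\to t$ | $s\to z$ | $z\to t$ |
|---|---|---|---|---|
| capacity | $KB$ | $KB/\Lambda$ | $2^{K+6}N$ | $8N/\Lambda$ |

**Rounds.** For each *level* $l=0,\dots,K-1$, partition $[\varepsilon,1]$ into intervals of length $10^{-l}\delta$, called *rounds*. Under inclusion the rounds form 10-ary trees, called *families*. The roots have level 0 and the leaves have level $K-1$.

A round $I$ of level $l$ owns the following parts of the network.

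1. A node $v_I$, entered by a wide arc from $y$ and a wide arc from $s$.
2. An *accelerator*: a path from $v_I$ with capacities $2^{-1},2^{-2},\dots,2^{-n-l}$. Its last arc $b_{I,0}$ is the *gate*.
3. *Batteries* $b_{I,1},\dots,b_{I,N}$. These are disjoint arcs, and $b_{I,p}$ has capacity $2^{p-n-l}$.

The *supplier* of $b_{I,p}$ is the $p$-th battery of the parent of $I$. If $I$ is a root, the supplier is the arc $s\to z$. Two wide arcs enter the tail of $b_{I,p}$: a *charge link* from the head of its supplier, and a *drain link* from the head of $b_{I,p-1}$.

The lags of the charge links and of the arcs $s\to v_I$ are fixed in §5.4.

### 5.3 The flows

**Base flows.** At all times, send rate $KB$ along $s,y,t$ and rate $8N$ along $s,z,t$.

**Scheduled flows.** Each scheduled flow has a constant rate during one window. It ends with an arc of its own, its *outlet*, leading to a new node. The outlet has capacity $\text{rate}/\lambda$, with $\lambda$ specified below. Outlets are connected to $t$ in §5.5.

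The family with root $[a,a+\delta]$ has three kinds of scheduled flow.

- **Priming**, one for each round $I$, of level $l$. The path is $s,y,v_I$, the accelerator, and an outlet. The rate is $(1+2\varepsilon)2^{-n-l}$, the window is $[a-4W-8KW,\ a-4W]$, and $\lambda=1+3\varepsilon$.

- **Charging**, one for each leaf $I$ and each $p\in\{1,\dots,N\}$. The path is $s,z$, the $p$-th batteries of the rounds from the root down to $I$, and an outlet. It uses charge links. The rate is $r_p=2^{p-n-K-1}$ and $\lambda=\frac12$. The windows are obtained by dividing
$$[a-3W-2^{1-p}W,\ a-3W-2^{-p}W]$$
equally among the leaves, in left-to-right order.

- **Burst**, one for each round $I$, of level $l$. The path is $s,y,v_I$, the accelerator, $b_{I,1},\dots,b_{I,N}$, and an outlet. It uses drain links. The rate is 1, the window is $[x_I^-,x_I^+]=I+l\delta$, and $\lambda=2^{l+1-K}$.

All windows lie in $[0,2]$. Within a family, priming comes first, then charging for $p=1,\dots,N$ in turn, then the bursts. The bursts lie in $[a,a+K\delta]$, and a round's burst starts no earlier than its parent's burst ends. A charging or burst outlet has half the capacity of the battery that feeds it.

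We need two bounds on total rates.

- The rates of all priming flows sum to at most $\frac32\sum_l5^l/D<B/2$. At most $K<B/2$ bursts run at once.
- For fixed $p$, each family sends charging mass $r_p2^{-p}W=8\delta$. Consecutive families are shifted by $\delta$. So at most $8/r_p$ (an integer) of these flows run at once, and the total charging rate over all $p$ is at most $8N$.

**Switching times.** Fix a battery $b=b_{I,p}$ and put

$$d=|I|/\mu_b=5^{-l}2^{-p}D .$$

Charging flows pass through $b$ during one interval, whose start we call $x_b$. They have total mass $8|I|$.

Let $S_b(x)$ be the base and scheduled mass through the supplier of $b$ during $[x_b,x]$, divided by the supplier's capacity. It has these properties.

- **(S1)** While $b$ is charged, $S_b'\le r_p/(2\mu_b)$. So $S_b\le4d$ when the charging ends.
- **(S2)** $S_b(x_I^-)\ge9d$.
- **(S3)** $S_b$ takes the value $6d$ at a unique time $x_b^*$, and has positive slope on both sides of that time.

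If $I$ is not a root, the supplier has capacity $2\mu_b$. Then $S_b$ rises by $4d$ during the charging of $b$, by $4d$ during that of each later sibling, and by $5d$ during the parent's burst. This gives (S1)–(S3).

If $I$ is a root, then $2^{-K-3}\le S_b'\le2^{-K-2}=r_p/(2\mu_b)$ throughout. Also $S_b(x_I^-)\ge3W\cdot2^{-K-3}=6D\ge12d$. Again (S1)–(S3) hold.

In particular, $x_b^*$ lies strictly between the end of the charging of $b$ and the start of its burst.

**Trickles.** After its window, each outlet $o$ carries flow at the small rate $\eta\mu_o$. We define the route of this *trickle* by tracing backwards to $s$:

- At the tail of a battery $b$, it uses the charge link before time $x_b^*$ and the drain link afterwards.
- At $v_I$, it comes from $y$ before time $x_I^+$ and directly from $s$ afterwards.

Every other node encountered has a unique incoming arc.

The trickles have total rate $o(1)$. By the order of the windows, no flow uses a gate before its priming, a battery before its charging, or an outlet before its window.

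### 5.4 Labels in the core

For each node $w\ne s,t$, in topological order, define $L_w$ as the minimum of $Y_e$ over the arcs entering $w$. Along the way, choose the remaining lags as follows.

- The lag of $s\to v_I$ makes the two arcs into $v_I$ tie at time $x_I^+$.
- The lag of the charge link of $b$ makes its two links tie at time $x_b^*$.

The inequality in (7) then holds at all these nodes. Equality needs checking only at nodes with two incoming arcs.

**Clocks.** The arcs $s\to y$ and $s\to z$ are busy from 0. We have $1\le L_y'\le1+\varepsilon$ and $L_z'<1$. So both clock arcs into $t$ have $Y_e(x)=\Lambda x$, as (7) requires. Also

$$L_{v_I}(x)=\min\{L_y(x),\ L_y(x_I^+)+\eta(x-x_I^+)\},\tag{8}$$

and flow always enters $v_I$ by an arc attaining this minimum.

**Lemma 9.** Each gate is busy from the start of its priming.

*Proof.* Before the burst, the other arcs of the accelerator have $f_e/\mu_e\le\frac34+o(1)$. By (P2), the gate's tail has label $L_y$ until then.

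During priming the lead grows at rate at least $\varepsilon$, so it reaches at least $8W$. From then until the burst, $L_y$ gains at most $(1+\varepsilon)(4W+K\delta)<7W$.

During the burst the gate has $f_e/\mu_e\ge2^{n+l}$, while its tail has slope at most $2^{n+l-1}+o(1)$ by (P1). So the lead grows. After the burst the tail gains only $o(1)$, by (8) and (P1). ∎

**Lemma 10.** Each battery $b$ is busy from $x_b$, and both its links satisfy (7).

*Proof.* Use induction in topological order. Let $b=b_{I,p}$. Let $U$ and $V$ be the functions $Y_e$ of its charge link and drain link. Measure all labels relative to the value $V(x_b)-6d$.

The arc $b_{I,p-1}$ is busy and has capacity $\mu_b/2$. After $x_b$ it carries only trickles and the burst of $I$. So, up to $o(1)$, the function $V$ equals $6d$ on $[x_b,x_I^-]$, rises linearly to $8d$ during the burst, and then stays there. Near $x_b^*$ its slope is $o(1)$.

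The supplier is also busy, so $U'=S_b'+o(1)$ on $[x_b,2]$. The tie at $x_b^*$ gives $U=S_b+o(1)$.

It follows that, for small $\eta$,

$$U<V\ \text{ on }[x_b,x_b^*),\qquad U>V\ \text{ on }(x_b^*,2].$$

In a fixed neighbourhood of $x_b^*$, this follows from the exact tie and the slopes, by (S3). Elsewhere it holds with a fixed margin, by (S2) and the monotonicity of $S_b$. So flow always uses the link attaining the minimum.

It remains to check the lead. During charging it grows, by (S1), and $Y_b$ reaches $8d+o(1)$. Afterwards the tail label is at most $V$. So the lead is at least $2d-o(1)$ until the burst. The burst adds $d$ at the head and $2d$ at the tail, both linearly. The lead therefore stays at least $d-o(1)$. ∎

**Lemma 11.** The head label of each outlet has slope at most $\Lambda$ before its window, exactly $\lambda$ during its window, and exactly $\eta$ afterwards.

*Proof.* We first show that each outlet is busy from the start of its window. By Lemmas 9 and 10, its tail has slope less than $\lambda$ during the window. Up to $o(1)$ we have the following, where $d$ refers to the battery that feeds the outlet.

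| outlet | lead at the end of the window | later gain of the tail |
|---|---|---|
| priming | $8W$ | at most $D$ |
| charging | $8d$ | $d$ |
| burst | $d$ | $0$ |

In each case the lead stays positive. This gives the two exact slopes.

Before its window, the outlet's head label equals its tail label. Up to time $a$, every arc upstream has $f_e/\mu_e\le1+2\varepsilon+o(1)$. By (P1) the slope is then below $\Lambda$. Only burst windows can start after $a$. Between $a$ and such a window, the tail is the head of a busy battery that carries only trickles, so its slope is $o(1)$. ∎

### 5.5 Connecting the outlets to the sink

Consider a group of outlets with the same rate $r$, the same $\lambda$, and non-overlapping windows. We connect the group to $t$ by one *lane*. Put $\kappa=r/(\Lambda-\lambda)$.

Choose $0=x_0<\dots<x_h=2$ so that each window is one of the intervals $[x_{k-1},x_k]$. Put $w_0=s$ and $w_{h+1}=t$, and add new nodes $w_1,\dots,w_h$. For $1\le k\le h$, the label of $w_k$:

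- equals $\Lambda x$ until $x_{k-1}$;
- has slope $\lambda$ on $[x_{k-1},x_k]$ if that interval is a window, and slope $\eta$ there otherwise;
- has slope $\eta$ after $x_k$.

For $0\le k\le h$, the difference $\Delta_k=L_{w_{k+1}}-L_{w_k}$ starts at 0 and is nondecreasing. It is constant once $w_{k+1}$ has slope $\eta$.

Join $w_k$ to $w_{k+1}$ by two arcs: a *narrow* arc of capacity $\kappa$ and lag 0, and a wide arc of lag $\Delta_k(2)$.

If $[x_{k-1},x_k]$ is a window, join the head of its outlet to $w_k$ by a wide arc. Choose the lag to give equality in (7) at $x_{k-1}$. By Lemma 11, this arc satisfies the inequality in (7) before that time and equality afterwards.

From $w_k$ to $w_{k+1}$, send a total rate of $\kappa\Lambda$ minus the outlet flow entering at $w_{k+1},\dots,w_h$. Flow is then conserved. This total is:

- $\kappa\Lambda$ while $w_{k+1}$ has slope $\Lambda$;
- $\kappa\Lambda-r=\kappa\lambda$ while it has slope $\lambda$;
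- at least $\kappa\lambda-o(1)>\kappa\eta$ while it has slope $\eta$.

Put rate $\kappa L_{w_{k+1}}'$ on the narrow arc and any remainder on the wide arc.

By (6), the narrow arc has $Y_e=L_{w_{k+1}}$. The wide arc has $Y_e\ge L_{w_{k+1}}$. It carries flow only when $\Delta_k$ has reached its final value, and then equality holds. So the lane satisfies (7). It delivers the constant rate $r\Lambda/(\Lambda-\lambda)$ to $t$.

We group the outlets as follows.

- Each priming outlet has its own lane. These lanes deliver at most $2K\cdot B/2=KB$.
- The burst outlets of each level share one lane. These lanes deliver at most $K^2$.
- For each $p$, at most $8/r_p$ charging windows overlap at any time. So they can be assigned greedily to $8/r_p$ lanes, each delivering at most $2r_p$. Over all $p$, these lanes deliver at most $16N$.

Adding the base flows, the total flow has a constant value

$$\Phi\le24N+2KB+K^2\le25n.\tag{9}$$

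### 5.6 The short routes

Now restrict the construction to $0\le x\le1$, so that $M=\Phi$. We add wide arcs that carry no flow, and we keep all labels unchanged.

Fix a round $I$ and $2\le j\le n$. Let $c_{I,j}$ be the head of the $j$-th arc of its accelerator. By (6) and (8),

$$L_{c_{I,j}}(x)\ge\begin{cases}L_y(x),&x\le x_I^+,\\ L_y(x_I^-)+2^j|I|,&x\ge x_I^+.\end{cases}\tag{10}$$

Suppose there is a round $I'$ of the same level, $2^{j-2}$ places after $I$. Add an arc $c_{I,j}\to v_{I'}$ of lag 0. We have $x_{I'}^+-x_I^-\le2^{j-1}|I|$ and $L_y'\le\frac54$. So (8) and (10) give $L_{v_{I'}}\le L_{c_{I,j}}$ for small $\eta$, and (7) holds.

If there is no such round, add an arc $c_{I,j}\to t$ of lag $4\varepsilon$. In this case $x_I^-+2^j|I|\ge1$, so (10) gives $L_{c_{I,j}}(x)\ge x$ on $[0,1]$. Since $x+4\varepsilon\ge\Lambda x$ there, (7) holds again.

The network is acyclic. One topological order lists $s$ and the clocks, then the accelerators of each level from left to right, then the batteries by increasing $l+p$, then the outlets, the lanes and $t$.

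Lemma 8 now gives a Nash flow with inflow rate $u=\Phi/\eta$ and makespan $\Lambda>1$.

**A fast schedule.** Fix a level and an index $j$. From each of the first $2^{j-2}$ rounds $I$ of that level, follow the path

$$s\to v_I\to\dots\to c_{I,j}\to v_{I'}\to\dots\to c_{I',j}\to\dots\to t .$$

Each round of the level lies on exactly one of these paths. Send rate $2^{-j-1}$ along each path, and do so for all levels and all $2\le j\le n$.

The $i$-th arc of an accelerator carries at most $\sum_{j\ge i}2^{-j-1}\le2^{-i}$, which is its capacity. All other arcs used are wide. We therefore have a feasible static flow of value

$$F=K(n-1)/8,$$

and $F\le u$ for small $\eta$.

On each path, only the first and last arcs have nonzero lag. The first has lag at most $L_y(x_I^+)\le\frac54(\varepsilon+D+K\delta)\le3\varepsilon$. So each path has length at most $7\varepsilon$.

Sending this flow for time $M/F$ creates no queues. By (9), it delivers all users by time

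$$7\varepsilon+\frac{200n}{K(n-1)}\le\frac{208}{K}.$$

The makespan price of anarchy therefore exceeds $K/208$. The number of arcs is $O(N10^K/\delta)=2^{2^{O(K)}}$. This proves Theorem 2. ∎

### 5.7 Proof of Corollary 3

We use two known facts about Nash flows over time with constant inflow rate. An initial segment of such a flow can be extended to all time [12, 13], and its earliest arrival times are unique [13].

Take the network of Theorem 2 and put an entry queue of capacity $u$ in front of $s$. All queues open at time 0. Let $\beta=1$. Choose $\alpha\in(0,1]$ so small that at most mass $M/4$ can reach $t$ in any interval of length $\alpha$.

Take an equilibrium, which exists by Lemma 4, and suppose $C<\frac12$. Users with $\sigma\ge0$ leave during $[C/(1+\alpha),\,C]$, so they have mass at most $M/4$. Hence mass at least $3M/4$ is waiting at time 0.

The entry queue releases these users at rate $u$, and they take quickest paths. By Lemma 5, later users do not affect them. They thus form an initial segment of a Nash flow over time. By uniqueness, a positive mass of them leaves after time $\frac12$. This contradicts $\theta\le C$.

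So $C\ge\frac12$. The fast schedule of §5.6 costs at most $416/K$ per user. The price of anarchy is therefore at least $K/832$. ∎

## References

1. H. Honnappa, R. Jain. Strategic arrivals into queueing networks: the network concert queueing game. arXiv:1112.3052; *Oper. Res.* 63 (2015), 247–259.
2. R. Jain, S. Juneja, N. Shimkin. The concert queueing game: to wait or to be late. *Discrete Event Dyn. Syst.* 21 (2011).
3. M. Haviv, L. Ravner. A survey of queueing systems with strategic timing of arrivals. arXiv:2006.12053.
4. R. Wang, H. Honnappa. The 'concert queueing game' with feedback routing. Preprint.
5. A. Bandyopadhyay, S. Juneja. Game of arrivals at a two queue network with heterogeneous customer routes. arXiv:2310.18149.
6. R. Koch, M. Skutella. Nash equilibria and the price of anarchy for flows over time. *Theory Comput. Syst.* 49 (2011).
7. U. Bhaskar, L. Fleischer, E. Anshelevich. A Stackelberg strategy for routing flow over time. arXiv:1010.3034.
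8. J. Correa, A. Cristi, T. Oosterwijk. On the price of anarchy for flows over time. *Math. Oper. Res.*, doi:10.1287/moor.2021.1173.
9. X. Chen, X. Deng, C. Wang. Network topology that excludes Braess's paradox and maintains monotonicity in flows over time. arXiv:2609.32738.
10. L. Graf, L. Ritter, L. Vargas Koch. Long-term behavior of Nash flows over time with tolls. arXiv:2611.36526.
11. L. Sering, M. Skutella. Multi-source multi-sink Nash flows over time. arXiv:1807.01098.
12. R. Cominetti, J. Correa, O. Larré. Dynamic equilibria in fluid queueing networks. *Oper. Res.* 63 (2015).
13. N. Olver, L. Sering, L. Vargas Koch. Continuity, uniqueness and long-term behavior of Nash flows over time. *FOCS 2021*, 851–860.
14. K. Han, T. Friesz, T. Yao. Existence of simultaneous route and departure choice dynamic user equilibrium. *Transp. Res. B* 53 (2013).
15. D. Frascaria, N. Olver. Algorithms for flows over time with scheduling costs. arXiv:1912.00082.
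16. G. Gallo, M. Grigoriadis, R. Tarjan. A fast parametric maximum flow algorithm and applications. *SIAM J. Comput.* 18 (1989).
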